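\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\FR}[1]{{#1}^{(\infty)}}
\newcommand{\comm}{{\dot\simeq}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
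\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\BMW}{BMW}
\DeclareMathOperator{\tr}{tr}

\title{An asymptotic formula for the number of lattices in products of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a factor $1+o(1)$, the number of commensurability classes of groups acting simply transitively on the vertices of a product of regular trees of valences $m$ and $n$ (BMW groups). We do the same for the virtually simple ones. The formulas are explicit and hold as $n\to\infty$, uniformly for $3\le m\le n$. For fixed $m$ they contain constants that are read off from an Erd\H{o}s--R\'enyi graph on $m$ vertices.
\end{abstract}

\maketitle

\section{Introduction}

Write $T_d$ for the $d$-valent tree. A subgroup of $\Aut(T_m)\times\Aut(T_n)$ is a \emph{BMW group of degree $(m,n)$} if its action on the vertices of $T_m\times T_n$ is free and transitive. The name refers to Burger--Mozes \cite{BM} and Wise \cite{Wise}, who found that such a group need not be residually finite and can even be virtually simple. See \cite[\S4]{Csurvey} for an introduction.

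In this paper we count BMW groups asymptotically, up to conjugacy and up to commensurability. The count rests on a description of a uniformly random BMW group.

\subsection*{Counting BMW groups}
Denote by $\BMW(m,n)$ the set of conjugacy classes of BMW groups in $\Aut(T_m)\times\Aut(T_n)$, by $\BMW_{\rm vs}(m,n)$ the subset of those with a simple subgroup of index $4$, and by $\comm$ abstract commensurability. Caprace \cite[Problem 4.26]{Csurvey} asked how fast $|\BMW(m,n)/\comm|$ grows. Lazarovich, Levcovitz and Margolis \cite[Theorem A]{LLM} proved that
\begin{equation}\label{eq:LLM}
(mn)^{\alpha mn}\le|\BMW_{\rm vs}(m,n)/\comm|\le|\BMW(m,n)/\comm|\le(mn)^{\beta mn}
\end{equation}
for some constants $0<\alpha<\beta$, once $m$ and $n$ are both large. In small degrees there are computer enumerations by Rattaggi \cite{Rat} and Radu \cite{Radu}.

We replace \eqref{eq:LLM} by asymptotic formulas. Let $z$ be the positive root of
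\begin{equation}\label{eq:z}
z+(m+n-2)z^2+(m-1)(n-1)z^4=1,
\end{equation}
and put
\begin{align*}
q_1&=z^2+(m-1)z^4,& q_2&=z^2+(n-1)z^4,& q_3&=z^4,\\
Q_1&=(n-1)q_1,& Q_2&=(m-1)q_2,& Q_3&=(m-1)(n-1)q_3,
\end{align*}
as well as $Q=Q_1+Q_2+Q_3$ and $\gamma_i=q_i/(1+Q_i)$. Define
\[E(m,n)=z^{-mn}\,e^{mn(f+\vartheta)}\,\Delta^{-1/2},\]
where
\begin{align*}
f={}&z+\tfrac12(m+n-2)z^2+\tfrac14Q_3-1,\\
\Delta={}&(1+Q)\bigl(1+Q_1-q_2-(n-1)q_3\bigr)^{m-1}\bigl(1+Q_2-q_1-(m-1)q_3\bigr)^{n-1}\\
&\times(1-q_1-q_2+q_3)^{(m-1)(n-1)},\\
\vartheta={}&\sum_{i=1}^2\Bigl(\frac{Q_i}{3(1+Q_i)}+\frac{Q_3}4\Bigr)\gamma_i^2+2Q_3\gamma_1\gamma_2-\frac{(Q_1\gamma_1+Q_2\gamma_2)^2}4\\
&-\frac{\bigl((Q_1+Q_3)\gamma_1+(Q_2+Q_3)\gamma_2\bigr)^2}{2(1+Q)}+q_3Q_3\Bigl(\frac18-\frac1{2(1+Q_1)(1+Q_2)}\Bigr).
\end{align*}
Let $\bbG_m$ be the random graph on $m$ vertices whose edges are present independently with probability $1-e^{-3/2}$. Give a graph the weight $1$ if it has no isolated vertex, $2^{1-j}$ if it has exactly one isolated vertex and $j$ other components, and $0$ otherwise. Let $\kappa_m$ be the expected weight of $\bbG_m$, and let $\sigma_m$ be the probability that $\bbG_m$ is connected.

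\begin{theoremA}\label{thm:A}
As $n\to\infty$, uniformly for $3\le m\le n$, we have $|\BMW(m,n)|\sim E(m,n)/(m!\,n!)$ and
\[|\BMW(m,n)/\comm|\sim\frac{\kappa_m\,E(m,n)}{(1+\delta_{mn})\,m!\,n!},\qquad
|\BMW_{\rm vs}(m,n)/\comm|\sim\frac{\sigma_m\,E(m,n)}{(1+\delta_{mn})\,m!\,n!},\]
where $\delta_{mn}$ is the Kronecker delta. The last formula is unchanged if the simple subgroup is allowed any finite index.
\end{theoremA}

The range cannot be enlarged, since for $m\le2$ there is a single commensurability class. Both constants tend to $1$ as $m\to\infty$, while $\kappa_3=1-e^{-9/2}$ and $\sigma_3=1-3e^{-3}+2e^{-9/2}$.

\begin{remark}
All three quantities are $n^{(m-2)n/2}e^{O(mn)}$. For fixed $m$, Theorems \ref{thm:count} and \ref{thm:Atree} give
\[E(m,n)\sim 2^{-m/2}(n/e)^{mn/2}e^{m\sqrt n+m(3m-4)/4}.\]
At the other end of the range,
\[\log E(n,n)=\tfrac12n^2\log n+\bigl(\tfrac12\log(1+\sqrt2)+\tfrac14(2\sqrt2-5)\bigr)n^2+O(n^{3/2}),\]
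where the coefficient of $n^2$ is negative. Thus \eqref{eq:LLM} holds for all large $m,n$ exactly when $\alpha<1/4$ and $\beta\ge1/2$.
\end{remark}

\subsection*{Random BMW groups}
The \emph{finite residual} $\FR\Gamma$ is the intersection of the finite-index subgroups of $\Gamma$. A BMW group is \emph{reducible} if it is virtually a product of two free groups, and \emph{irreducible} otherwise.

\begin{theoremA}\label{thm:B}
Choose $\Gamma$ uniformly from $\BMW(m,n)$, and let $r$ be the number of orbits of its local action on $T_m$. As $n\to\infty$, uniformly for $3\le m\le n$, the law of $r$ is within total variation distance $o(1)$ of that of the number of components of $\bbG_m$. With probability $1-o(1)$:
\begin{enumerate}
\item if $r=m$, then $\Gamma$ is reducible;
\item if $r<m$, then $\Gamma/\FR\Gamma\cong(\bbZ/2)^{*r}\times\bbZ/2$;
\item if $r=1$, then $\FR\Gamma$ is simple.
\end{enumerate}
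\end{theoremA}

\begin{remark}
The proportion of virtually simple groups is therefore $\sigma_m+o(1)$. It tends to $1$ when both degrees grow, as predicted in \cite[Conjecture 1.4]{LLM}, but not when one degree is fixed. Radu \cite{Radu} showed that every valence $d\ge4$ occurs in a virtually simple BMW group. We know of no earlier example with a trivalent factor.
\end{remark}

\begin{remark}
Torsion-free BMW groups form a negligible part of $\BMW(m,n)$, so our results do not count them. Our measure is the uniform one, not the random model of \cite[\S5]{LLM}. Two results on permutation groups quoted in \S\ref{sec:Atree} and \S\ref{sec:Btree} depend on the classification of finite simple groups.
\end{remark}

\subsection*{Outline}
In \S\ref{sec:inv} we recall the structure sets of \cite{LLM}, which we view as tilings of a grid. We estimate local probabilities for random tilings in \S\ref{sec:random}, count tilings in \S\ref{sec:count}, and pass to conjugacy classes in \S\ref{sec:conj}. The local actions are determined in \S\ref{sec:Atree} and \S\ref{sec:Btree}. Theorem \ref{thm:B} is proved in \S\ref{sec:residual} and Theorem \ref{thm:A} in \S\ref{sec:comm}. The reader who accepts Theorem \ref{thm:count} may skip \S\ref{sec:count}.

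\section{Involutive BMW groups}\label{sec:inv}

Throughout, $3\le m\le n$ and $n$ is large. By passing to subsequences we may assume, whenever convenient, that $m$ is fixed or that $m\to\infty$. The letters $c,C$ stand for positive constants whose values may change. We write a.a.s.\ for ``with probability $1-o(1)$''.

We count the identity permutation as an involution. Let $I(k)$ be the number of involutions in $\Sym(k)$, and let $J(k)=I(k)^2/k!$. By \cite{CHM}, $I(k)\ge\sqrt k\,I(k-1)$ and $I(k)\sim2^{-1/2}(k/e)^{k/2}e^{\sqrt k-1/4}$. Hence $J$ is non-decreasing and
\begin{equation}\label{eq:J}
ce^{\sqrt k}\le J(k)\le Ce^{2\sqrt k}.
\end{equation}

\subsection{Structure sets and tilings}
Let $V=[m]\times[n]$. The \emph{cell} $(i,k)$ lies in row $i$ and column $k$. A \emph{tile} is a set $\{i,j\}\times\{k,l\}$. It is a \emph{monomer} if it has one cell, a \emph{row} or \emph{column domino} if it consists of two cells of one row or one column, and a \emph{rectangle} if it has four cells. It is \emph{thin} if $i=j$ and \emph{thick} otherwise. A \emph{tiling} of $U\subseteq V$ is a partition of $U$ into tiles. Let $Z(U)$ be the number of tilings of $U$, and let $Z=Z(V)$.

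The tilings of $V$ are the $(m,n)$-structure sets of \cite{LLM}. The group $\Sym(m)\times\Sym(n)$ acts on them by \emph{relabeling}. A BMW group is \emph{involutive} if every edge of $T_m\times T_n$ is reversed by one of its elements. Put $A=\{a_1,\dots,a_m\}$ and $B=\{b_1,\dots,b_n\}$.

\begin{proposition}[{\cite[\S2.1]{LLM}}]\label{prop:LLM}
For each tiling of $V$, the group
\[\Gamma=\gen{A\sqcup B\mid a_i^2,\ b_k^2,\ a_ib_ka_jb_l\text{ for each tile }\{i,j\}\times\{k,l\}}\]
is an involutive BMW group whose Cayley graph is the $1$-skeleton of $T_m\times T_n$. This gives a bijection between tilings up to relabeling and involutive BMW groups up to conjugacy.
\end{proposition}

\subsection{Local actions}
The subgroups $\gen A$ and $\gen B$ are free products of groups of order $2$. They are the stabilizers of the base vertices of $T_n$ and $T_m$ respectively. For each tile $\{i,j\}\times\{k,l\}$ set $\alpha_i(k)=l$ and $\beta_k(i)=j$. The involutions $\alpha_i\in\Sym(n)$ generate the local action on $T_n$, and the involutions $\beta_k\in\Sym(m)$ generate the local action on $T_m$ \cite[\S2.2]{LLM}. These are the \emph{$B$-tree} and \emph{$A$-tree local actions}.

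Let $\calG$ be the graph on $[m]$ in which two rows are adjacent if some thick tile lies in them. Its components are the orbits of the $A$-tree local action.

\subsection{Virtual simplicity}
Let $\Gamma^+$ be the type-preserving subgroup of $\Gamma$, which has index $4$. We use the following extension of a theorem of Burger--Mozes.

\begin{theorem}[{\cite[Corollary 1.4]{Cradius}}]\label{thm:ji}
Let $\Gamma$ be an irreducible BMW group of degree $(m,n)$, with $m,n\ge3$. If both local actions are $2$-transitive and contain the alternating group, then every proper quotient of every finite-index subgroup of $\Gamma$ is finite.
\end{theorem}

Reducible groups are residually finite. So if the local actions are as in the theorem and $\FR\Gamma=\Gamma^+$, then $\Gamma^+$ is simple.

\section{Random structure sets}\label{sec:random}

In this section we show that tiles occur almost independently. For use in \S\ref{sec:count} we allow a parameter $t\in[0,1]$, and all estimates are uniform in $t$.

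Give each monomer $e$ the weight $p_e=\mu:=1-t+tz$, and each other tile the weight $p_e=tz^{|e|}$. By \eqref{eq:z}, $z\asymp n^{-1/2}$ and the weights of the tiles through a cell add up to $1$. Let $\pi_1=\mu,\pi_2,\pi_3,\pi_4$ be the contributions of the monomer, the row dominoes, the column dominoes and the rectangles. Then
\[\mu\ge z,\qquad \pi_1+\pi_2\ge c,\qquad \pi_3+\pi_4=O(m/n),\]
and the tiles through two given cells have total weight $O(1/n)$.

The weight of a tiling is the product of the weights of its tiles. Let $Z_t(U)$ be the total weight of the tilings of $U$. A \emph{random tiling} is chosen with probability proportional to its weight, so it is uniform when $t=1$. For $S\subseteq U$ put $R_U(S)=Z_t(U\setminus S)/Z_t(U)$. Given disjoint tiles with union $S$ all occur with probability $R_U(S)\prod p_e$. For $v\in U\setminus S$,
\begin{equation}\label{eq:rec}
R_U(S)=\sum_{v\in e\subseteq U\setminus S}p_eR_U(S\cup e).
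\end{equation}
We often \emph{reveal} the tiles through chosen cells one after another. Given the revealed tiles, the rest is a random tiling of the uncovered cells. A row or column is \emph{untouched} if it meets no revealed tile.

\begin{lemma}\label{lem:crude}
Let $v\in U\subseteq V$, and let $n_v$ be the number of cells of $U$ in the row of $v$. Then $c\le R_U(v)\le Cn/n_v$.
\end{lemma}

\begin{proof}
Put $U'=U\setminus v$, so that
\begin{equation}\label{eq:inv}
1/R_U(v)=\sum_{v\in e\subseteq U}p_eR_{U'}(e\setminus v).
\end{equation}
We always have $R_{U'}(S)\le\mu^{-|S|}$, which gives the lower bound for $t\le1/2$. Let $t\ge1/2$ and $v=(i,k)$. In a random tiling of $U'$, let $M$ and $M'$ count the monomers in row $i$ and in column $k$, and let $N_l$ count the row dominoes with columns $k,l$. Then \eqref{eq:inv} reads
\[\frac1{R_U(v)}=\mu+\frac{tz^2}\mu\bbE(M+M')+\frac{z^2}\mu\bbE\sum_{l:\ (i,l)\text{ a monomer}}N_l.\]
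Condition on all tiles other than the thin tiles of row $i$, and let these cover $w$ cells. Merging two monomers into a domino shows that $\bbE M(M-1)\le\mu^2w/(tz^2)$. So $\bbE M\le3\mu\sqrt w/z$, and each of the $w$ cells is a monomer with probability at most $3\mu/(z\sqrt w)$. Likewise $\bbE M'\le3\mu\sqrt m/z$. By Cauchy--Schwarz, the last term above is at most $3z\,\bbE(\sum_lN_l^2)^{1/2}$.

Merging two row dominoes shows that $\bbE\sum_lN_l(N_l-1)$ is $t$ times the expected number of cells of column $k$ that lie in rectangles. Hence $\bbE\sum_lN_l^2\le m$, and $1/R_U(v)\le1+9z\sqrt n\le C$.

Inserting this lower bound into \eqref{eq:inv} gives $1/R_U(v)\ge\mu+ctz^2(n_v-1)\ge cn_v/n$.
\end{proof}

Thus boundedly many disjoint tiles in $U$ all occur with probability at least $c\prod p_e$. If $|V\setminus U|\le n/2$, the probability is also at most $C\prod p_e$. We use these two facts without further reference. Since $n(n-1)\cdots(n-x+1)\ge(n/e)^x$, the lemma also gives
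\begin{equation}\label{eq:remove}
Z(V\setminus X)\le(C/\sqrt n)^{|X|}Z\qquad\text{for every }X\subseteq V.
\end{equation}

\begin{lemma}\label{lem:sharp}
If $|V\setminus U|\le\sqrt n$ and $v\in U$, then $R_U(v)=1+O(n^{-1/8})$.
\end{lemma}

\begin{proof}
\textbf{Step 1: moving a hole along its row.} Let $\eps(s)\in[0,1]$ be least such that $Z_t(U\setminus v')\ge(1-\eps(s))Z_t(U\setminus v)$ whenever $|V\setminus U|\le s$ and $v=(i,k)$, $v'=(i,k')$ lie in $U$. Let $s\le n/4$, and expand $Z_t(U\setminus v)$ according to the tile $e$ through $v'$. Let $e'$ be obtained from $e$ by replacing column $k'$ with $k$.

If $e$ is thin, which has probability at least $c$, then $v\cup e=v'\cup e'$. Otherwise let $j$ be the second row of $e$. Except with probability $O(s/n)$ we have $(j,k)\in U$, and then $U\setminus(v\cup e)$ and $U\setminus(v'\cup e')$ differ by moving a hole along row $j$. Therefore
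\[\eps(s)\le(1-c)\eps(s+4)+O(s/n).\]
Iterating gives $\eps(2\sqrt n)=O(n^{-1/2})$. So, for $U$ as in the lemma and $|S|$ bounded, $R_U(S)$ depends only on the number of cells of $S$ in each row, up to an error $O(n^{-1/2})$.

\textbf{Step 2: comparing rows.} Let $\rho_i$ be the number of monomers in row $i$ divided by $\mu n$. For bounded $r$, Step 1 gives $\bbE(\rho_{i_1}\cdots\rho_{i_r})=R_U(S)+O(n^{-1/2})$, where $S$ is any set of $r$ cells with rows $i_1,\dots,i_r$. In particular these moments are bounded. Writing a bar for the average over rows, put
\[Y_i=\pi_1\rho_i+\pi_2\rho_i^2+\pi_3\rho_i\overline\rho+\pi_4\rho_i^2\overline{\rho^2}-1.\]
By \eqref{eq:rec}, $\bbE(gY_i)=O(n^{-1/2})$ for every monomial $g$ of bounded degree in the $\rho_j$. Hence $\bbE Y_i^2=O(n^{-1/2})$. Since
\[|Y_i-Y_j|\ge\pi_1|\rho_i-\rho_j|+\pi_2|\rho_i-\rho_j|^2,\]
we get $\|\rho_i-\rho_j\|_2=O(n^{-1/8})$. Replacing every $\rho_j$ in $Y_i$ by $\rho_i$ now gives
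\[\bbE|\rho_i-1|\le\bbE\bigl|\pi_1\rho_i+(\pi_2+\pi_3)\rho_i^2+\pi_4\rho_i^4-1\bigr|=O(n^{-1/8}).\qedhere\]
\end{proof}

\section{Counting structure sets}\label{sec:count}

This section is devoted to the following result.

\begin{theorem}\label{thm:count}
$Z=E(m,n)\exp(O(m/n^2))$.
\end{theorem}

We show that the logarithmic derivative of $Z_t(V)$ is close to a rational function of bounded degree, which we identify from its Taylor series at $t=0$. The method draws on the ratio recursions of Liebenau--Wormald \cite{LW}, on the loop equations of matrix models \cite{GM}, and on cumulant expansions as in \cite{IMZ}.

Take commuting variables $x_v$, $v\in V$, with $x_v^2=0$, and put $u_v=x_v-1$. Write $x^S=\prod_{v\in S}x_v$, and similarly for other families indexed by cells. For $|T|\ge2$ let $q_T=\sum_{e\supseteq T}z^{|e|}$. This equals $q_1$ for a row domino, $q_2$ for a column domino, $q_3$ for any other subset of a rectangle, and $0$ otherwise. Then
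\begin{equation}\label{eq:W}
\sum_ep_ex^e=tmnf+\sum_vx_v+tW,\qquad W=\sum_{|T|\ge2}q_Tu^T.
\end{equation}
The coefficient of $x^V$ in $\exp(\sum p_ex^e)$ is $Z_t(V)$. Let $\calR(g)$ be the coefficient of $x^V$ in $g\exp(\sum p_ex^e)/Z_t(V)$, so that $\calR(x^S)=R_V(S)$. Put $D(S)=\calR(u^S)$ and $\Phi(t)=\log Z_t(V)-tmnf$. Then
\begin{equation}\label{eq:Phi}
\Phi(0)=0,\qquad\Phi'(t)=\sum_{|T|\ge2}q_TD(T),\qquad\sum_{|T|\ge2}q_T=O(mn).
\end{equation}

Let $K$ be the $V\times V$ matrix with zero diagonal and $K_{uv}=q_{\{u,v\}}$. Its spectral projections are built from averaging over rows and over columns. The eigenvalues of $1+K$, with their multiplicities, are the factors of $\Delta$. They are at least $1-O(1/n)$, so $(1+tK)^{-1}$ has bounded norm on $\ell^\infty(V)$.

\begin{lemma}\label{lem:apriori}
For fixed $k\ge3600$ and $|S|=k$, we have $D(S)=O(n^{-3})$.
\end{lemma}

\begin{proof}
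We may assume $t>0$. Put $\delta=n^{-1/10}$ and $p=\pi_1+\pi_2$. Let $\nu_v$ and $\chi_v$ indicate that $v$ lies in a monomer and in a thin tile respectively. With $\xi_v=\nu_v/\mu-\chi_v/p$ and $\eta_v=\chi_v/p-1$, we have
\[D(S)=\bbE\prod_{v\in S}(\nu_v/\mu-1)=\sum_{T\subseteq S}\bbE(\xi^T\eta^{S\setminus T}).\]

\textbf{Claim.} Outside an event of probability $\exp(-n^c)$:
\begin{enumerate}[(i)]
\item for each non-empty set $X$ of at most $k$ rows, the mean of $\eta^{X\times\{l\}}$ over all columns $l$ is $O(\delta)$;
\item if $m\ge\sqrt n$, the same holds with rows and columns exchanged;
\item each row has $\mu n(1+O(\delta))$ monomers.
\end{enumerate}

Let $y$ be the mean in (i). Choose $r=\lfloor n^{1/4}\rfloor$ independent uniform columns $l$, and reveal the tiles meeting $X\times\{l\}$ for each in turn. The next column is untouched with probability $1-O(n^{-1/4})$. So by Lemma \ref{lem:sharp} the next value of $\eta^{X\times\{l\}}$ has conditional expectation $O(n^{-1/8})$. For small $c$ it follows that $\bbE(1\pm cy)^r\le(1+O(n^{-1/8}))^r$, and Markov's inequality gives (i). The proof of (ii) is the same.

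By (i), the thin tiles of a row cover $w=pn+O(\delta n)$ cells. Given $w$, the probabilities of $j+2$ and of $j$ monomers in the row have ratio
\begin{equation}\label{eq:ratio}
\frac{\mu^2(w-j)}{tz^2(j+1)(j+2)},
\end{equation}
which decreases with $j$. For $j=x\mu n$ with $x$ near $1$ this is
\[(1+O(n^{-1/2}))\,\frac{\pi_2+\mu(1-x)+O(\delta)}{\pi_2x^2}.\]
As $\mu+\pi_2\ge c$, it is at most $1-\delta$ for $x=1+C\delta$ and at least $1+\delta$ for $x=1-C\delta$. Since $\delta^2\mu n\ge cn^{3/10}$, this proves (iii) and the claim.

The exceptional event contributes negligibly to $D(S)$. On its complement we use the following observation. Let $g_1,\dots,g_r$, with $r\le k$, be functions on a set of size $N\ge2k$. By M\"obius inversion, the mean of $\prod g_s(y_s)$ over tuples of distinct points $y_s$ is a bounded linear combination, over the partitions of $[r]$, of the products
\[\prod_{\text{parts }P}N^{1-|P|}\operatorname{mean}\Bigl(\prod_{s\in P}g_s\Bigr).\]
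In each of the three applications below, a part with $|P|\ge2$ contributes $O(n^{-(|P|-1)/2})=O(\delta^{|P|})$.

First average over the permutations of the cells covered by thin tiles within each row. These preserve the law of the tiling, the exceptional event and $\eta$. On these cells $\xi$ has mean $O(\delta)$ and $|\xi|^s$ has mean $O(\mu^{1-s})$, and elsewhere $\xi=0$. So $\xi^T$ is replaced by $\chi^T\prod_i\theta_i$. Here $\theta_i$ is invariant under permutations of the columns, and is $O(\delta^s)$ if $T$ has $s$ cells in row $i$. This suffices if $|T|\ge30$.

If $|T|<30$, then $30$ columns or $30$ rows meet $S$ but not $T$. For $m\ge\sqrt n$, averaging over all permutations of the columns, or of the rows, gives $O(\delta^{30})$ by (i) or (ii). For $m<\sqrt n$ we have $|\eta_v|\le C(1-\chi_v+n^{-1/2})$, and $s$ given cells all lie in thick tiles with probability $O((m/n)^{s/4})$. So $\bbE|\eta^{S\setminus T}|=O(n^{-|S\setminus T|/8})$, which again suffices.
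\end{proof}

An estimate for power series in $t$ holds \emph{coefficientwise} if it holds for each coefficient, with a constant that may depend on the exponent.

\begin{lemma}\label{lem:rational}
There is a rational function $\Lambda(t)$ of bounded degree such that $\Phi'=\Lambda+O(m/n^2)$, both on $[0,1]$ and coefficientwise. Its denominator has bounded coefficients and is bounded away from $0$ on $[0,1]$.
\end{lemma}

\begin{proof}
For $v\notin S$, \eqref{eq:rec} gives $\calR\bigl(u^S(\sum_{e\ni v}p_ex^e-1)\bigr)=0$, that is,
\begin{equation}\label{eq:loop}
D(S\cup v)+t\sum_{T\not\subseteq\{v\}}q_{T\cup v}\calR(u^Su^T)=0.
\end{equation}
Let $|S|$ be bounded. The sets $T$ are of three kinds.
\begin{itemize}
\item Singletons outside $S$ contribute $\sum_{w\notin S}K_{vw}D(S\cup w)$.
\item Larger sets disjoint from $S$ contribute values $D(S')$ with $|S'|\ge|S|+2$, with total weight $O(1)$.
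\item Sets meeting $S$ have total weight $O(1/n)$. As $u_w^2=-1-2u_w$, they contribute values $D(S')$ with $|S'|\ge|S|-3$.
\end{itemize}
By induction on the exponent of $t$, it follows that $D(S)=O(n^{-|S|/4})$ coefficientwise.

Form a vector $\mathbf D$ with one entry $D(S\cup v)$ for each relabeling class of pairs $(S,v)$ with $v\notin S$ and $|S|<3600$. Its length is bounded. By Lemma \ref{lem:apriori} and the last paragraph, \eqref{eq:loop} takes the form
\[(1+tM)\mathbf D=t\mathbf b+O(n^{-3}),\]
both on $[0,1]$ and coefficientwise, where $M$ and $\mathbf b$ are bounded and independent of $t$.

Up to $O(1/n)$, the matrix $M$ is block triangular with respect to $|S|$. Its diagonal block for $S$ is the compression of $K$ to $V\setminus S$, acting on the functions invariant under the stabilizer of $S$. Setting the columns of $K$ indexed by $S$ to zero changes $K$ by $O(1/n)$ in norm. So the diagonal blocks of $1+tM$ have bounded inverses, and $(1+tM)^{-1}$ is bounded on $[0,1]$. In particular $|\det(1+tM)|\ge c$ there. Substituting $\mathbf D=(1+tM)^{-1}t\mathbf b+O(n^{-3})$ into \eqref{eq:Phi} proves the lemma.
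\end{proof}

Let $\Psi(t)$ be obtained from $mn\vartheta-\frac12\log\Delta$ by replacing each $q_i$ with $tq_i$, and so each $Q_i$ with $tQ_i$.

\begin{lemma}\label{lem:taylor}
$\Phi=\Psi+O(m/n^2)$ coefficientwise.
\end{lemma}

\begin{proof}
We absorb $t$ into $q_T$, $q_i$, $Q_i$ and $K$. All estimates are coefficientwise. By \eqref{eq:W}, $e^\Phi=\gen{e^W}$, where $\gen g$ is the coefficient of $x^V$ in $g\exp(\sum x_v)$. Under this functional the $u_v$ are independent, and $\gen{e^{su_v}}=(1+s)e^{-s}$. So their first cumulant is $0$, and for $d\ge2$ their $d$th cumulant is $(-1)^{d-1}(d-1)!$. Expanding moments in cumulants and taking the logarithm gives
\[\Phi=\sum_\calH\frac{\Sigma(\calH)}{|\Aut\calH|}\prod_{y}(-1)^{\deg y-1}(\deg y-1)!,\qquad
\Sigma(\calH)=\sum_\phi\prod_Tq_{\phi(T)}.\]
Here $\calH$ runs over the connected hypergraphs of minimum degree at least $2$, with vertices $y$ and with edges $T$ of size $2$, $3$ or $4$, possibly repeated. The map $\phi$ sends vertices to cells and is injective on each edge. Each power of $t$ involves finitely many $\calH$. We sort them by the cycle rank $\ell$ of their incidence graph.

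\textbf{Case 1: $\ell\ge3$.} For the moment let $\calH$ be connected with arbitrary degrees. Split $\Sigma(\calH)$ according to which pairs of vertices within each edge go to the same row, and which to the same column. The row coincidences generate an equivalence relation on the vertices. Form a graph on its classes, with one edge for each $T$ that occupies two rows, and let $\ell_1$ be its cycle rank. Define $\ell_2$ in the same way using columns. The weight $q_{\phi(T)}$ carries a factor $O(1/n)$ if $T$ occupies two rows, and another if it occupies two columns. So this part of $\Sigma(\calH)$ is $O(mn\cdot n^{-\ell_1-\ell_2})$.

A real cycle of the incidence graph is a function on incident pairs $(y,T)$ that sums to zero at every $y$ and at every $T$. Summing it over the rows and over the columns of each $T$ gives a cycle in each of the two graphs. If this linear map is injective, then $\ell_1+\ell_2\ge\ell$.

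An element of the kernel vanishes on the edges of size at most $3$. On each $4$-edge it vanishes everywhere or nowhere. So a non-zero kernel gives a non-empty family of $4$-edges that covers each of its vertices at least twice. This family spans a loopless subgraph of minimum degree at least $2$ in both graphs, so $\ell_1,\ell_2\ge1$. Suppose that $\ell_1=\ell_2=1$. Then both subgraphs are cycles, so each class meets at most two members of the family. If two members share a vertex, they must then share its row neighbour and its column neighbour, and hence all four vertices.

It follows that $\Sigma(\calH)=O(m)$ whenever $\ell\ge1$, and that $\Sigma(\calH)=O(m/n^2)$ whenever $\ell\ge3$ and no $4$-edge is repeated. Now let $\calH$ have minimum degree at least $2$, a repeated $4$-edge and a further edge. Delete one copy of the repeated edge. What remains contains a cycle, since a hypertree with at least two edges has vertices of degree one in two different edges. So $\Sigma(\calH)=O(q_3m)=O(m/n^2)$. The only hypergraph left is the doubled $4$-edge, which contributes $mn\,q_3Q_3/8$.

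\textbf{Case 2: $\ell=1$.} These hypergraphs are cycles. They contribute
\[\sum_{j\ge2}\frac{(-1)^j\tr K^j}{2j}=-\frac12\log\det(1+K)=-\frac12\log\Delta.\]

\textbf{Case 3: $\ell=2$.} Put $H=(1+K)^{-1}$ and $G=1-H$. Let $G_0,G_1,G_2,G_3$ be the entries of $G$ at two cells that are equal, share only a row, share only a column, or share neither. As for every positive power of $K$, the first three are $O(1/n)$ and the last is $O(n^{-2})$. From $G=K-KG$ we get
\begin{equation}\label{eq:G}
G_1=\gamma_1,\qquad G_2=\gamma_2,\qquad G_0=-Q_1\gamma_1-Q_2\gamma_2
\end{equation}
up to $O(n^{-2})$.

The incidence graph is a figure eight, a dumbbell or a theta graph. Its branch points are vertices or edges of $\calH$. The sum over all chains joining two branch points is $G$ if both are vertices, $H$ if one is a vertex, and $-H$ if both are edges. Call three cells of a rectangle a \emph{hook}, fix a hook $L$, and put $P=Q_3(G_1+G_2+G_3)$. The contributions to $\Phi/(mn)$ are as follows.
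\[
\begin{array}{ll}
\text{figure eight at a vertex}&-\frac34G_0^2\\[3pt]
\text{figure eight at an edge}&\frac14Q_3(G_1^2+G_2^2+G_3^2)\\[3pt]
\text{all dumbbells}&\dfrac{QG_0^2+2G_0P-P^2}{2(1+Q)}=\dfrac{G_0^2}2-\dfrac{(P-G_0)^2}{2(1+Q)}\\[9pt]
\text{theta on two vertices}&\frac13\sum_uG_{uv}^3\\[3pt]
\text{theta on a vertex and an edge}&2Q_3\sum_v\prod_{u\in L}H_{uv}\\[3pt]
\text{theta on two edges}&-\frac12q_3Q_3\sum_\phi\prod_{u\in L}H_{u\phi(u)}
\end{array}
\]
In the last line $\phi$ runs over the maps from $L$ onto a hook.

Up to $O(n^{-3})$, the sum in the fourth line is $\sum_{i=1}^2\gamma_i^2Q_i/(1+Q_i)$. With the same error, the sum in the fifth line is $\gamma_1\gamma_2$, which comes from the corner of $L$. In the sixth line, the moves that take a cell into a prescribed different row, or a prescribed different column, have total weight $O(1/n)$. So up to $O(1/n)$ we may assume that $\phi$ fixes the corner and keeps the other two cells in its row and its column respectively. The sum is therefore $(1+Q_1)^{-1}(1+Q_2)^{-1}+O(1/n)$. By \eqref{eq:G}, the six lines and the term $q_3Q_3/8$ from Case 1 add up to $\vartheta+O(n^{-3})$.
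\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Write $\Lambda-\Psi'=g/h$, where $g$ and $h$ are polynomials of bounded degree, $h$ has bounded coefficients, and $|h|\ge c$ on $[0,1]$. By Lemmas \ref{lem:rational} and \ref{lem:taylor}, the coefficients of $g=(\Lambda-\Psi')h$ are $O(m/n^2)$. So $\Phi'=\Psi'+O(m/n^2)$ on $[0,1]$. Now integrate, and use $Z=z^{-mn}Z_1(V)$.
\end{proof}

From now on $t=1$, so random tilings are uniform.

\section{Counting conjugacy classes of BMW groups}\label{sec:conj}

We next discard the groups that are not involutive or that have symmetries. This is analogous to the passage from labelled to unlabelled regular graphs \cite{Bol}.

\begin{theorem}\label{thm:conj}
All but $o(Z/(m!\,n!))$ elements of $\BMW(m,n)$ are involutive and have a tiling that is fixed by no non-trivial relabeling. If $m=n$, we may also require that the tiling is not a relabeling of its transpose. In particular, $|\BMW(m,n)|\sim Z/(m!\,n!)$.
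\end{theorem}

We encode general BMW groups by a variant of Radu's data \cite[\S3]{Radu}. Index rows and columns by the sets $A$ and $B$ of elements that move the base vertex to a horizontal or a vertical neighbour. Let $\iota_A$ and $\iota_B$ be inversion on these sets. Each cell $(a,b)$ determines a square $ab'=ba'$. Put $\alpha(a,b)=(a^{-1},b')$ and $\beta(a,b)=(a',b^{-1})$. Then $\alpha$ and $\beta$ are commuting involutions of $V$, where $\alpha$ changes the row of each cell by $\iota_A$ and $\beta$ changes the column by $\iota_B$.

We call any such $(\iota_A,\iota_B,\alpha,\beta)$ a \emph{datum}. A BMW group is determined up to conjugacy by its datum up to relabeling. Note that $\alpha v$ and $\beta v$ determine $\alpha\beta v$, and that $v$ and $\alpha\beta v$ determine $\alpha v$ and $\beta v$. For $U\subseteq V$, let $Z^{\iota_A,\iota_B}(U)$ count the pairs $(\alpha,\beta)$ of this kind on $U$. The orbits of $\gen{\alpha,\beta}$ are tiles when $\iota_A=\iota_B=1$, so $Z^{1,1}(U)=Z(U)$.

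\begin{lemma}\label{lem:iota}
For every $U$,
\[Z^{\iota_A,\iota_B}(U)\le\min\{Z^{1,\iota_B}(U),Z^{\iota_A,1}(U)\}\le Z(U).\]
If $\iota_A$ moves $r$ rows, then $Z^{\iota_A,1}(V)\le n^{-9r}Z$. If $\iota_B$ moves $s$ columns and $m$ is large, then $Z^{1,\iota_B}(V)\le n^{-9s}Z$.
\end{lemma}

\begin{proof}
Fix $\beta$, and label each of its orbits by the multiset $\lambda$ of its rows. Let $G_\lambda$ be the group of permutations of the cells with label $\lambda$ that preserve rows and commute with $\beta$. It is a symmetric or hyperoctahedral group, so each of its elements is a product of two involutions. Thus $|G_\lambda|\le i_\lambda^2$, where $i_\lambda$ is its number of involutions.

For $\iota_A=1$ there are $\prod i_\lambda$ choices of $\alpha$. In general, a label fixed by $\iota_A$ still contributes $i_\lambda$. A pair $\lambda\ne\iota_A\lambda$ contributes $|G_\lambda|$ if the two labels occur equally often, and $0$ otherwise. This and the symmetric argument give the first assertion.

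Keeping track of the labels with one element and using \eqref{eq:J}, we get
\[Z^{\iota_A,1}(V)\le C^rZ\;\bbE\exp\Bigl(-\tfrac12\sum_{i\text{ moved}}\sqrt{M_i}\Bigr),\]
where $M_i$ counts the monomers in row $i$ of a random tiling. Let $h=\lceil\log^3n\rceil$. Keep revealing the tile through an uncovered cell of a moved row in which fewer than $h$ monomers have been found, and stop when $rh/2$ monomers have been found. Until then more than half of the moved rows are available, so the process can go on for $rn^{2/3}/8$ steps. Each step finds a monomer with probability at least $c/\sqrt n$. So $\sum\sqrt{M_i}\ge r\sqrt h/2$, except with probability $\exp(-crn^{1/6})$. This proves the second assertion. The same argument proves the third if $m\ge n^{2/3}$.

By the first assertion and \eqref{eq:remove},
\begin{equation}\label{eq:extend}
\text{a pair $(\alpha,\beta)$ on $X$ has at most $(C/\sqrt n)^{|X|}Z$ extensions to $V$.}
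\end{equation}
Let $m<n^{2/3}$, and choose one at a time the orbits of $\gen{\alpha,\beta}$ that meet the moved columns. There are at least $ms/4$ of them. The orbit of a given cell has size $2$, with at most $2m$ choices, or size $4$, with at most $mn$ choices. So $Z^{1,\iota_B}(V)\le(Cm/n)^{ms/4}Z$, which suffices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conj}]
Let $F(\iota_A,\iota_B,g)$ count the data fixed by a relabeling $g=(g_A,g_B)$ that commutes with $(\iota_A,\iota_B)$. By Burnside's lemma, the first assertion follows if the sum of $F$ over all triples other than $(1,1,1)$ is $o(Z)$.

\textbf{Case 1: $m\to\infty$.} Suppose $g$ moves $u$ rows and columns in total. The set $X$ of cells that it moves is invariant, and $|X|\ge um/2$. Choose $(\alpha,\beta)$ on $X$ one $\gen{\alpha,\beta,g}$-orbit $O$ at a time. The orbit of $v$ consists of $1$, $2$ or $4$ cycles of $g$, each of length $d\ge2$. If one of $\alpha v,\beta v,\alpha\beta v$ lies in the cycle of $v$, then it is $v$ or $g^{d/2}v$. So there are $O(1)$, $O(n)$ or $O(n^2)$ choices respectively, which is always $O(n^{|O|/4})$. By \eqref{eq:extend},
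\[F\le(Cn^{-1/4})^{|X|}Z\le n^{-9u}Z.\]
The geometric mean of this bound and the two bounds of Lemma \ref{lem:iota} is $n^{-3(r+s+u)}Z$. There are at most $(2n)^{r+s+u}$ triples with given $r,s,u$, so the sum is $o(Z)$.

\textbf{Case 2: $m$ is fixed.} Lemma \ref{lem:iota} covers the triples $(\iota_A,1,1)$. Suppose $\gen{\iota_B,g_B}$ moves $s$ columns and has $d\le s/2$ orbits on them. The group $\bbZ/2\times\bbZ$ has at most $3(j-1)!$ transitive actions on $j$ points. So there are at most $C^sn^s/d!$ such pairs $(\iota_B,g_B)$.

The group $\gen{\beta,g}$ has at most $md$ orbits on the set $X_0$ of cells in these columns, each of size at least $2$. The involution $\alpha$ permutes the orbits of $\gen{\beta,g}$ and is determined on each by the image of one cell.

Let $g_A=1$ and $s\ge2$. There are at most $C^s$ choices of $\beta$ on $X_0$, and at most $C^ss^{md/2}$ choices of $\alpha$ on the orbits that it keeps inside $X_0$. Each other orbit has at most $n$ choices and adds at least two cells to $X=X_0\cup\alpha X_0$. So \eqref{eq:extend} gives $F\le C^s(s^d/n^s)^{m/2}Z$. As $d!\ge s^de^{-s}$, these triples contribute at most
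\[Z\sum_{s\ge2}\sum_{d\le s/2}C^s(s^d/n^s)^{m/2-1}\le Z\sum_{s\ge2}C^sn^{-s/4}=o(Z).\]

Let $g_A\ne1$. There are at most $C^n$ choices of $\beta$, and $\gen{\beta,g}$ has at most $(m-1)(n-s)+md$ orbits on $V$. For given $s,d$ the contribution is at most $C^nn^y$, where
\[y=s-d+\tfrac12\bigl((m-1)(n-s)+md\bigr)\le\tfrac12mn-\tfrac14n.\]
This is negligible, since $Z\ge I(n)^m\ge(n/e)^{mn/2}$.

Finally let $m=n$. If a tiling has no symmetries and is a relabeling of its transpose, then it can be relabeled so as to equal its transpose. Its tiles then come in mirror pairs, apart from at most $n$ that meet the diagonal. So there are at most $C^{n^2}n^{n^2/4}=o(Z/n!^2)$ such classes.
\end{proof}

By Theorem \ref{thm:conj}, we may replace a uniform element of $\BMW(m,n)$ by the group $\Gamma$ of a uniform tiling. We do so from now on.

\section{The $A$-tree local action}\label{sec:Atree}

\begin{theorem}\label{thm:Atree}
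If $m$ is fixed, then $\calG$ converges in law to $\bbG_m$, and a.a.s.\ no two thick tiles share a column. If $m\to\infty$, then a.a.s.\ the $A$-tree local action contains $\Alt(m)$.
\end{theorem}

For fixed $m$, the local action is thus a.a.s.\ the product of the symmetric groups on the components of $\calG$.

\begin{proof}
Let $m$ be fixed. The thick tiles in two given rows have total weight $nz^2+\binom n2z^4\to3/2$. By Lemma \ref{lem:sharp}, the numbers of thick tiles in the various pairs of rows have, in the limit, the joint factorial moments of independent Poisson variables of mean $3/2$. The expected number of pairs of thick tiles that share a column is $O(1/n)$.

Let $m\to\infty$, and fix a set $F$ of five rows. Repeat the following $\lfloor n/40\rfloor$ times: choose an untouched column $k$ and reveal the tiles meeting $F\times\{k\}$. Each time they are all thin with probability at least $c$. So, except with probability $e^{-cn}$, we obtain a set $Y$ of at least $cn$ columns $k$ for which $\beta_k$ fixes $F$ pointwise. The other cells of these columns are still uncovered, because every revealed tile meets a row of $F$.

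Split the remaining rows into non-empty sets $S,S'$ with $s=|S|\le|S'|$. Reveal the tiles through $S\times Y$ until one of them meets a row of $S'$. Until then $S'\times Y$ is uncovered, so each step succeeds with probability at least $cm/n$. At least $s|Y|/4$ steps are available, so the probability of failure is at most $e^{-csm}$.

A union bound over $F$ and $S$ shows that a.a.s.\ the pointwise stabilizer of any five rows is transitive on the others. So the local action is $6$-transitive, and hence contains $\Alt(m)$ \cite{Cam}.
\end{proof}

\section{The $B$-tree local action}\label{sec:Btree}

\begin{theorem}\label{thm:Btree}
A.a.s.\ the involutions $\alpha_1,\dots,\alpha_m$ are distinct and generate a group containing $\Alt(n)$.
\end{theorem}

A thin tile $\{i\}\times\{k,l\}$ gives the relation $a_ib_ka_i=b_l$. We first show that these relations suffice to conjugate a given tuple of generators to any other. This is also the main tool in \S\ref{sec:residual}.

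\begin{proposition}\label{prop:tuples}
Fix $r$, and condition on the occurrence of boundedly many given tiles contained in rows $1$ and $2$. Then two given $r$-tuples of distinct elements of $B$ are a.a.s.\ conjugate by an element of $\gen A$.
\end{proposition}

\begin{proof}
By passing through a third tuple, we may assume that the two tuples are disjoint.

\textbf{Case 1: $m\ge\sqrt n$.} Put $L=2r+1$. A \emph{route} consists of distinct rows $i_1,\dots,i_L\ge3$ and distinct columns $k_s^j$, for $1\le s\le r$ and $0\le j\le L$, where $(k_s^0)_s$ and $(k_s^L)_s$ are the given tuples. It \emph{occurs} if all the dominoes $\{i_j\}\times\{k_s^{j-1},k_s^j\}$ occur, and then $a_{i_1}\cdots a_{i_L}$ is the required element. By Lemma \ref{lem:sharp}, the number $X$ of routes that occur satisfies $\bbE X\sim m^Ln^{r(L-1)}z^{2rL}$. Pairs of routes with no common domino contribute at most $(1+o(1))(\bbE X)^2$ to $\bbE X^2$.

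Suppose that the second route shares $h\ge1$ dominoes with the first, lying in $j$ rows, and that $d$ of its $r$ strands are shared entirely. This fixes $j$ of its rows and at least $h-d$ of its intermediate columns. So such pairs contribute $O(m^{-j}n^d)(\bbE X)^2$. Since $d>0$ forces $j=L$, this is $o((\bbE X)^2)$. By Chebyshev's inequality, $X>0$ a.a.s.

\textbf{Case 2: $m<\sqrt n$.} We change one entry at a time. Given distinct columns $k_1,\dots,k_{r-1},k,l$, we need an element that commutes with every $b_{k_s}$ and conjugates $b_k$ to $b_l$. We use only $a_1,a_2,a_3$, regard the given columns as touched, and reveal fewer than $n^{0.6}$ tiles in all.

For a reduced word $w=w'a$ with last letter $a$, put $\hat w=w'aw'^{-1}$. Call a set of reduced words \emph{admissible} if they begin with $a_3$, have length $(\log n)^{O(1)}$, and none is a prefix of another. Let $\{w_1,w_2,w_3\}$ be admissible and let $H=\gen{\hat w_1,\hat w_2,\hat w_3}$. In the Cayley tree of $\gen{a_1,a_2,a_3}$, the element $\hat w_s$ exchanges the half-tree of words beginning with $w_s$ with its complement. These three half-trees are disjoint.

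Choose $d$ with $2^d\asymp n^{0.55}$. Let $\calW$ consist of the reduced forms of $gw_1$, where $g$ is a reduced word of length $d$ in the $\hat w_s$ that does not end in $\hat w_1$. By ping-pong, $\calW$ is an admissible set of $2^d$ words, all ending in the last letter $a$ of $w_1$. Moreover $w'aw''^{-1}\in H$ whenever $w'a,w''a\in\calW$.

We \emph{explore $\calW$ from a column $x$} as follows. Assign $x$ to the empty word. Suppose that $w$ has been assigned the column $y$, and that $wa_i$ is a proper prefix of a word of $\calW$. Reveal the tile through $(i,y)$. If it is a new row domino whose other column was untouched, assign that column to $wa_i$. The assigned columns are distinct, and $w^{-1}b_xw=b_y$ when $y$ is assigned to $w$. If $wa_i\in\calW$, we call $(i,y)$ its \emph{final cell}.

A given step along a given word fails with probability $O(n^{-0.4})$. Indeed, this bounds the probability that its tile is a monomer, is thick, or leads to a touched column. It also bounds the probability that its cell is covered by a tile revealed from another cell. By Markov's inequality, a.a.s.\ half of the words of $\calW$ have a final cell that is uncovered at the end of the exploration.

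Explore from $k_1$, and then reveal the tiles through the final cells. Each is a monomer with probability at least $c/\sqrt n$, so a.a.s.\ three of them are. The corresponding words $w$ form a new admissible triple, whose elements $\hat w$ lie in $H$ and commute with $b_{k_1}$. Repeating this for $k_2,\dots,k_{r-1}$, we may assume that $H$ commutes with every $b_{k_s}$.

Now explore from both $k$ and $l$, and reveal the tiles through $cn^{0.55}$ final cells of the first exploration. Each is joined by a row domino to a final cell of the second with probability at least $cn^{-0.45}$. So a.a.s.\ this happens for some words $w'a$ and $w''a$. Then $w'aw''^{-1}\in H$ conjugates $b_k$ to $b_l$.
\end{proof}

\begin{lemma}\label{lem:connected}
A.a.s.\ the following hold:
\begin{enumerate}[(i)]
\item every row contains at least $cn$ row dominoes;
\item for all but $o(n)$ columns $k$, the pair $(b_1,b_k)$ is conjugate to $(b_1,b_2)$ by an element of $\gen A$;
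\item every non-empty set of at most $cn$ columns is joined to its complement by a row domino.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), reveal the tiles through $\lfloor n/4\rfloor$ successive uncovered cells of a row. Each is a row domino with probability at least $c$, so (i) fails for this row with probability at most $e^{-cn}$. Part (ii) follows from Proposition \ref{prop:tuples} and Markov's inequality.

For (iii), fix a set $S$ of $s\le cn$ columns and reveal the tiles through $[m]\times S$. They cover at most $2s$ cells of any row. So each step gives a row domino leaving $S$ with probability at least $c$, and none does with probability at most $(1-c)^{ms/4}$. This suffices if $m\ge\log^2n$.

For smaller $m$, give a tile $e$ the weight $(C/\sqrt n)^{|e|}$, as in \eqref{eq:remove}. Exclude the row dominoes leaving $S$. The remaining tiles through a given cell that cover $j$ cells of $[m]\times S$ have total weight at most $(C(s+m)/n)^{j/2}$. So (iii) fails with probability at most
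\[\sum_{1\le s\le cn}\Bigl(\frac{en}s\Bigr)^s\Bigl(\frac{C(s+m)}n\Bigr)^{3s/2}=o(1).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Btree}]
By Lemma \ref{lem:connected}(ii), the stabilizer of column $1$ has an orbit of size $n-o(n)$. By (iii), the local action is therefore transitive. It also follows that it preserves no partition into $l$ parts with $2\le l\le l_0$, for any fixed $l_0$. We exclude the remaining subgroups by a union bound, as in \cite{Dixon,LS} and \cite[\S7]{LLM}.

Condition on the thick tiles. Let $W_i$ be the set of columns in which row $i$ is uncovered, and let $w_i=|W_i|$. The restrictions $\alpha_i|_{W_i}$ are independent uniform involutions, and $I(w_i)\ge e^{-n}n^{w_i/2}$. We may assume that every $w_i\ge cn$, and then the $\alpha_i$ are a.a.s.\ distinct. We may also assume that
\[\sum_iw_i\ge2n+cmn.\]
This follows from Lemma \ref{lem:connected}(i) if $m\to\infty$. For fixed $m$ it holds because the expected number of thick tiles is bounded.

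Fix a partition into $l>l_0$ parts of size $d=n/l\ge2$. If $\alpha_i$ preserves it, then its action on the parts is already known, except on the at most $w_i/d$ parts inside $W_i$. This leaves at most $C^nl^{w_i/(2d)}d^{w_i/2}$ possibilities for $\alpha_i$, with total probability at most $C^nl^{-(1-1/d)w_i/2}$. There are at most $e^nl^{(1-1/d)n}$ such partitions. So one of them is invariant with probability at most $(Cl^{-c})^{mn}$. The sum over $l$ is $o(1)$ if $l_0$ is large.

The primitive subgroups of $\Sym(n)$ fall into $n^{O(\log n)}$ conjugacy classes \cite{PyS}. Those not containing $\Alt(n)$ have order at most $4^n$ \cite{PrS}. So the $\alpha_i$ all lie in one of the latter with probability at most
\[n!\,n^{O(\log n)}\prod_i\frac{4^n}{I(w_i)}\le(Cn^{-c})^{mn}.\qedhere\]
\end{proof}

\section{The finite residual of a random BMW group}\label{sec:residual}

In this section we show that a single thick tile is enough to determine the finite quotients of $\Gamma$.

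\begin{theorem}\label{thm:residual}
A.a.s., if $\calG$ has an edge, then $\FR\Gamma$ contains every $b_kb_l$, and every $a_ia_j$ with $i,j$ in the same component of $\calG$.
\end{theorem}

The next lemma compares two copies of a permutation action, one of which extends to an infinite group of tree automorphisms. This way of defeating residual finiteness goes back to Wise \cite{Wise} and Burger--Mozes \cite[\S2]{BM}.

\begin{lemma}\label{lem:gadget}
Let $\sigma=(1\,2)$ and $\tau=(1\,3)(2\,4)$. Suppose that distinct $x_1,\dots,x_4,y_1,\dots,y_4\in B$ and $g_0,g_1,h\in\gen A$ satisfy, for $\eps\in\{0,1\}$,
\begin{gather*}
g_\eps x_s=x_{\sigma^\eps(s)}g_\eps\quad(s\le3),\qquad g_\eps x_4=x_4g_{1-\eps},\\
g_\eps y_s=y_{\sigma^\eps(s)}g_\eps,\qquad hx_s=x_{\tau(s)}h,\qquad hy_s=y_{\tau(s)}h\quad(s\le4).
\end{gather*}
Then in every finite quotient of $\Gamma$ two of the $y_s$ have the same image.
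\end{lemma}

\begin{proof}
Identify the vertices of $T_n$ with the cosets $w\gen A$, for $w\in\gen B$. The group $F=\gen{g_0,g_1,h}$ permutes the $x_s\gen A$ and the $y_s\gen A$ through the same homomorphism $\rho\colon F\to\Sym(4)$. For $g\in F$ we have $gx_s\in x_{\rho(g)s}F$ and $gy_sg^{-1}=y_{\rho(g)s}$.

Suppose the $y_s$ are distinct modulo a normal subgroup $N$ of finite index. Then $\rho$ is trivial on $F\cap N$, so each $x_s$ normalizes $F\cap N$. Hence $F\cap N$ fixes the subtree of words in $x_1,\dots,x_4$, and $F$ acts on this subtree through a finite group.

Encode the end $x_{1+p_0}x_{3+q_0}x_{1+p_1}x_{3+q_1}\cdots$, where $p_i,q_i\in\{0,1\}$, by the series $p=\sum p_iX^i$ and $q=\sum q_iX^i$ over $\mathbb F_2$. The relations show that $g_0$ and $hg_0h^{-1}$ act by
\[(p,q)\mapsto\Bigl(p+\frac X{1+X}q,\ q\Bigr)\qquad\text{and}\qquad(p,q)\mapsto\Bigl(p,\ q+\frac1{1+X}p\Bigr).\]
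The product of these matrices has trace $X/(1+X)^2$, which is transcendental over $\mathbb F_2$. So it has infinite order, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:residual}]
Condition on the occurrence of a thick tile $\{i_0,i_1\}\times\{k,l\}$, where possibly $k=l$. Reveal the tiles in rows $i_0,i_1$ at successive untouched columns. Each column gives, with probability at least $c$, two row dominoes leading to distinct untouched columns. So a bounded number of trials gives seven successes with probability as close to $1$ as we wish.

Name the corresponding generators $x_1,x_2,x_3,y_1,\dots,y_4$, and put $x_4=b_k$. For each of the seven write $b^\eps=a_{i_\eps}ba_{i_\eps}$. These fourteen elements and $b_l$ are distinct elements of $B$. By Proposition \ref{prop:tuples}, a.a.s.\ some $u\in\gen A$ commutes with $b_l$ and satisfies
\[ux_s^\eps u^{-1}=x^\eps_{\sigma^\eps(s)}\quad(s\le3),\qquad uy_s^\eps u^{-1}=y^\eps_{\sigma^\eps(s)}\quad(s\le4).\]
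Put $g_\eps=a_{i_\eps}ua_{i_\eps}$. The relation of the thick tile gives
\[g_\eps b_k=a_{i_\eps}ub_la_{i_{1-\eps}}=a_{i_\eps}b_lua_{i_{1-\eps}}=b_kg_{1-\eps},\]
so $g_0,g_1$ are as in Lemma \ref{lem:gadget}. The proposition also provides $h$, and elements conjugating each pair $(y_s,y_{s'})$, $s\ne s'$, to $(b_1,b_2)$. When all this succeeds, the lemma shows that $b_1b_2\in\FR\Gamma$.

The expected number of thick tiles is of order $m^2$. So the expected number for which the construction fails is $o(m^2)$. For fixed $m$, a.a.s.\ there is no such tile. If $m\to\infty$, Lemma \ref{lem:sharp} and Chebyshev's inequality show that a.a.s.\ there are at least $cm^2$ thick tiles. In both cases, a.a.s.\ $b_1b_2\in\FR\Gamma$ if $\calG$ has an edge.

Denote images in $\Gamma/\FR\Gamma$ by bars. By Lemma \ref{lem:connected}(ii), the set $S=\{k:\bar b_k\ne\bar b_1\}$ has size $o(n)$. By (i), every row contains a row domino avoiding $S$, so every $\bar a_i$ commutes with $\bar b_1$. Hence no row domino leaves $S$, and $S$ is empty by (iii). A thick tile in rows $i,j$ now gives $\bar a_i=\bar a_j$.
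\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The law of $r$ is given by Theorems \ref{thm:conj} and \ref{thm:Atree}. If $r=m$, then $\Gamma=\gen B\rtimes\gen A$, where $\gen A$ permutes $B$. This group is reducible. If $r<m$, then the quotient of $\Gamma$ by the elements listed in Theorem \ref{thm:residual} is $(\bbZ/2)^{*r}\times\bbZ/2$. It is residually finite, so it equals $\Gamma/\FR\Gamma$. If $r=1$, then $\FR\Gamma=\Gamma^+$, which is simple by Theorems \ref{thm:ji}, \ref{thm:Atree} and \ref{thm:Btree}.
\end{proof}

\section{Counting commensurability classes of BMW groups}\label{sec:comm}

In \cite{LLM}, commensurability is controlled by a theorem of Burger--Mozes--Zimmer \cite{BMZ} that requires primitive local actions. We also have to treat intransitive ones, so we use the following two results instead. A $G$-tree without inversions is \emph{strongly slide-free} if two edges $e,e'$ at a vertex $v$ lie in the same $G_v$-orbit whenever $G_e\le G_{e'}$.

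\begin{theorem}[{\cite[Theorem 1.1.2]{KL}}]\label{thm:KL}
A quasi-isometry between two products of two regular trees of valences at least $3$ is, after possibly exchanging the factors, at bounded distance from a product of quasi-isometries.
\end{theorem}

\begin{theorem}[{\cite[Corollary 1.3]{For}, see also \cite{Gui}}]\label{thm:For}
Two minimal strongly slide-free $G$-trees with the same elliptic subgroups are equivariantly isomorphic.
\end{theorem}

\begin{definition}
For an involutive BMW group $\Gamma$, let $\Pi$ be the set of products $\alpha_i\alpha_j$, where $i\ne j$ lie in the same component of $\calG$. We call $\Gamma$ \emph{rigid} if:
\begin{enumerate}[({R}1)]
\item $\calG$ has no isolated vertex, and the conclusions of Theorems \ref{thm:Btree} and \ref{thm:residual} hold;
\item the group generated by the products $\beta_k\beta_l$ is transitive on each component of $\calG$, and the stabilizer of a row in this group fixes no row of another component;
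\item if $\theta\in\Sym(n)$ normalizes $\Pi$, and $\alpha_i\theta\alpha_i=\theta^{-1}$ for all $i$ in some component of $\calG$, then $\theta=1$.
\end{enumerate}
When the two degrees are equal, we require the same of the transposed tiling.
\end{definition}

\begin{proposition}\label{prop:rigid}
Let $\Gamma,\Gamma'$ be commensurable rigid groups of degrees $(m,n)$ and $(m',n)$, where $3\le m,m'\le n$. Then $m=m'$, and their tilings agree up to relabeling and, if $m=n$, transposition.
\end{proposition}

\begin{proof}
Let $N=\FR\Gamma$, and let $G\le\Gamma^+$ have finite index, so that $N\le G$. By (R1), the vertex stabilizers of both $N$ and $G$ in $T_m$ are conjugates of $\gen B^+$, the subgroup of words of even length. So $T_m$ is a strongly slide-free $G$-tree by (R2). The local action of $N$ on $T_n$ is normal in that of $\Gamma$ and contains some $\alpha_i\alpha_j\ne1$. It is therefore transitive, and $T_n$ is strongly slide-free too.

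Choose $G$ isomorphic to a finite-index subgroup of $\Gamma'^+$. By Theorem \ref{thm:KL}, the factors can be matched so that the same subgroups of $G$ have bounded orbits in corresponding trees. Theorem \ref{thm:For} gives equivariant isomorphisms of these trees. The factors can be exchanged only if all the valences are equal, and in that case we transpose $\Gamma'$. So $m=m'$, and some $\psi\in\Aut(T_m)\times\Aut(T_n)$ conjugates $N$ to $\FR{\Gamma'}$.

Label the edges in the source and target of $\psi$ as in the Cayley graphs of $\Gamma$ and $\Gamma'$. Let $v$ be a vertex of $T_m$. Two edges of $\{v\}\times T_n$ have the same label exactly when they lie in the same $N_v$-orbit. So $\psi$ changes these labels by a permutation $\nu_v\in\Sym(n)$, which depends only on the $N$-orbit of $v$. Suppose that a horizontal edge over $vv'$ has label $i$ and that its image has label $i'$. The squares containing this edge give
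\begin{equation}\label{eq:nu}
\nu_{v'}\alpha_i=\alpha'_{i'}\nu_v,\qquad\nu_v\alpha_i=\alpha'_{i'}\nu_{v'}.
\end{equation}
By (R2), two horizontal edges at a vertex over $v$ have labels $i,j$ in the same component exactly when their projections lie in the same $N_v$-orbit. For such edges \eqref{eq:nu} gives $\nu_v\alpha_i\alpha_j\nu_v^{-1}=\alpha'_{i'}\alpha'_{j'}$. Hence $\nu_v\Pi\nu_v^{-1}=\Pi'$ for all $v$, and $\theta=\nu_v^{-1}\nu_{v'}$ normalizes $\Pi$.

By \eqref{eq:nu}, $(\theta\alpha_i)^2=1$ for every label $i$ over $vv'$. These labels form a component of $\calG$, so $\theta=1$ by (R3). Thus all the $\nu_v$ are equal. Since the $\alpha_i$ are distinct, \eqref{eq:nu} now shows that $i'$ determines $i$. So $\psi$ induces a relabeling of the tilings.
\end{proof}

Condition (R3) holds for any component whose involutions generate a group containing $\Alt(n)$, since $\Alt(n)$ normalizes no non-trivial cyclic subgroup of $\Sym(n)$. So for $m\to\infty$ the group $\Gamma$ is a.a.s.\ rigid. For fixed $m$ we need more information.

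\begin{lemma}\label{lem:fixedm}
Let $m$ be fixed. A.a.s.\ the following hold for all $i\ne j$, where $\pi=\alpha_i\alpha_j$.
\begin{enumerate}[(a)]
\item The involutions $\alpha_i,\alpha_j$ have different numbers of fixed points, and $\gen{\alpha_i,\alpha_j,\alpha_k}\ge\Alt(n)$ for $k\notin\{i,j\}$.
\item The groups $\gen{\alpha_i,\alpha_j,\alpha_k\alpha_l}$ and $\gen{\alpha_i,\alpha_j,\alpha_k\pi\alpha_k}$ are transitive whenever the indices appearing in them are distinct.
\item The order of $\pi$ exceeds $n^{1/3}$. Let $w$ run over the reduced words in $A$ of length $2$ or $4$ whose first and last letters are not $a_i$ or $a_j$, and let $x$ run over the fixed points of $\pi$. Then distinct pairs $(w,x)$ give columns $w(x)$ in $\pi$-cycles of distinct lengths.
\end{enumerate}
Moreover, the expected number of fixed points of $\pi$ is bounded.
\end{lemma}

\begin{proof}
Let $X$ be the total number of common orbits of the pairs $\alpha_i,\alpha_j$. Lemma \ref{lem:crude} gives $\bbE X=O(1)$, which proves the last assertion. At most $2^X$ tilings have given involutions $\alpha_1,\dots,\alpha_m$, and $Z\ge I(n)^m$. So it suffices to prove (a)--(c) for independent uniform involutions.

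(a) The probabilities of $y+2$ and of $y$ fixed points have ratio $(n-y)/((y+1)(y+2))$. So the number of fixed points is a.a.s.\ $(1+o(1))\sqrt n$, and each value has probability $o(1)$. The second statement is Theorem \ref{thm:Btree} for $m=3$, conditioned on the absence of thick tiles. That event has limiting probability $e^{-9/2}>0$.

(b) Let $S,S'$ be sets of $s\le n/2$ columns, with $|S\setminus S'|=d$. A uniform involution $\alpha$ maps $S$ to $S'$ with probability $I(s-d)\,d!\,I(n-s-d)/I(n)$. Hence
\[\sum_{S'}\bbP(\alpha S=S')^2=\binom ns^{-1}\sum_{d=0}^s\frac{J(s-d)J(n-s-d)}{J(n)}\le\binom ns^{-1}(s+1)J(s)=:\eps_s.\]
So $\bbP(\alpha S=S')\le\eps_s^{1/2}$, and a product of two independent involutions preserves $S$ with probability at most $\eps_s$. The first group thus has at most $\binom ns\eps_s^2$ invariant $s$-sets on average.

By \eqref{eq:J} and Markov's inequality, a.a.s.\ $\pi$ has at most $\binom ns^{1/4}$ invariant $s$-sets for every $s$. If $S$ is invariant under the second group, then $\alpha_kS$ is one of them. On this event the expected number of such $S$ is at most $\binom ns^{5/4}\eps_s^{3/2}$. All three error terms are at most $e^{O(\sqrt s)}\binom ns^{-1/4}$, whose sum over $1\le s\le n/2$ is $o(1)$.

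(c) Follow the $\gen{\alpha_i,\alpha_j}$-orbit of a random column. Each step meets a fixed point with probability of order $n^{-1/2}$, and meets a given column with probability $O(1/n)$. So a.a.s.\ two independent random columns lie on paths of different sizes, both greater than $n^{1/3}$. Each such path is a single cycle of $\pi$.

Now condition on $\alpha_i,\alpha_j$, and follow the words $w$ from the points $x$, revealing the other involutions as needed. A.a.s.\ no step meets a fixed point or returns to a point already reached. The last step of each word is then a new value of an involution other than $\alpha_i,\alpha_j$. So the columns $w(x)$ are within total variation distance $o(1)$ of independent uniform columns, and (c) follows.
\end{proof}

If $\calG$ has no isolated vertex, put $\hat\Gamma=\Gamma$. If it has exactly one, say $*$, let $\hat\Gamma$ be the subgroup of index $2$ generated by $B$ and the elements $a_i$, $a_*a_ia_*$ with $i\ne*$. This is an involutive BMW group of degree $(2m-2,n)$. Its tiling, the \emph{double}, consists of the rows $i\ne*$ and a second copy of them in which the columns are permuted by $\alpha_*$. Exchanging the copies and applying $\alpha_*$ is a symmetry of the double, which we call the \emph{swap}.

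\begin{lemma}\label{lem:double}
Let $m$ be fixed. A.a.s., if $\calG$ has at most one isolated vertex, then $\hat\Gamma$ is rigid. If it has exactly one, then the swap is the only non-trivial relabeling that preserves the double.
\end{lemma}

\begin{proof}
Condition (R1) follows from Theorems \ref{thm:Btree} and \ref{thm:residual}. The involutions of the double are distinct by Lemma \ref{lem:fixedm}(a), and because $\alpha_i\alpha_*$ has order greater than $2$.

The probability that some thin tile has all its columns in thick tiles, and lies in a row that contains no thick tile, is $O(n^{-1/2})$. Together with Theorem \ref{thm:Atree}, this shows that a.a.s.\ no two thick tiles of $\hat\Gamma$ share a column. So its $\beta_k$ are trivial or transpositions, and some are trivial. This gives (R2).

Let $\theta$ be as in (R3). After conjugating by $\alpha_*$ if necessary, the relevant component is a component of $\calG$. By Lemma \ref{lem:fixedm}(a), we may assume that it is a pair $\{i,j\}$. Then $\theta$ commutes with $\pi=\alpha_i\alpha_j$, so it preserves the lengths of $\pi$-cycles. A column $x$ of a thick tile in rows $i,j$ is fixed by $\pi$, and so is $\theta x$. Let $\rho\in\Pi\setminus\{\pi^{\pm1}\}$. Both $\rho$ and $\theta\rho\theta^{-1}$ are given by words as in (c), and $\theta(\rho x)=(\theta\rho\theta^{-1})(\theta x)$. Hence $\theta x=x$ and $\theta$ commutes with $\rho$. The fixed set of $\theta$ is therefore non-empty and invariant under $\alpha_i$, $\alpha_j$ and $\Pi$. By (b), $\theta=1$.

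By (a), a symmetry of the double takes each row to itself or to its copy. After composing with the swap if necessary, it fixes two adjacent rows $i,j$ and their copies. The four corresponding involutions generate a subgroup of index at most $2$ in $\gen{\alpha_i,\alpha_j,\alpha_*}$. This subgroup has trivial centralizer, so the symmetry fixes all columns, and hence all rows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The first formula follows from Theorems \ref{thm:count} and \ref{thm:conj}. Call an element of $\BMW(m,n)$ \emph{typical} if it has all the properties that we have shown to hold a.a.s. The others number $o(|\BMW(m,n)|)$, so it suffices to count the commensurability classes that contain a typical element.

If $m\to\infty$, a typical group is rigid and $\Gamma^+$ is simple. By Proposition \ref{prop:rigid} and Theorem \ref{thm:conj}, each of these classes contains $1+\delta_{mn}$ typical elements. Since $\kappa_m,\sigma_m\to1$, both formulas follow.

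Let $m$ be fixed. We sort the typical groups by the number of isolated vertices of $\calG$.

\textbf{Case 1: at least two.} If $\calG$ has no edge, then $\Gamma$ is reducible, and all such groups form one class. Otherwise let $k,l$ be isolated, let $ij$ be an edge, and put $\rho=\alpha_k\alpha_l$. Conjugating $a_k$ and $a_l$ by a power of $a_ka_l$, and keeping the other generators, gives a new BMW presentation of $\Gamma$. By Lemma \ref{lem:fixedm}(c) we obtain at least $n^{1/3}/2$ tilings in this way.

A permutation of the columns that takes one of these tilings to another centralizes the transitive group $\gen{\alpha_i,\alpha_j,\rho}$. That centralizer acts freely on the non-empty fixed set of $\alpha_i\alpha_j$, which we may assume has size at most $\log n$. So the class of $\Gamma$ contains at least $cn^{1/3}/\log n$ elements of $\BMW(m,n)$. Such classes are negligible.

\textbf{Case 2: none.} By Lemma \ref{lem:double} and Proposition \ref{prop:rigid}, these groups are pairwise incommensurable. Since $m\ne2m-2$, none is commensurable with a typical group from Case 3.

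\textbf{Case 3: exactly one.} Let $\calG$ have $j$ other components. Choose one of the two copies of each of them in the double, and add the row $*$. This gives $2^j$ tilings with the same double, so their groups are commensurable. A relabeling between two of them extends to a symmetry of the double. By Lemma \ref{lem:double}, they represent exactly $2^{j-1}$ elements of $\BMW(m,n)$.

Conversely, let $\Gamma'$ be a typical group from this case that is commensurable with $\Gamma$. By Proposition \ref{prop:rigid}, the two doubles differ by a relabeling. It carries one swap to the other, so $\Gamma'$ is one of these $2^{j-1}$ elements.

So, up to a negligible error, each group contributes the weight of its graph $\calG$ to the number of classes. By Theorem \ref{thm:Atree}, the average weight tends to $\kappa_m$.

Finally, if $\calG$ is disconnected, then $\Gamma$ maps onto $\bbZ/2*\bbZ/2$ and is not virtually simple. If $\calG$ is connected and $\Gamma$ is typical, then $\Gamma^+$ is simple and we are in Case 2. This gives the constant $\sigma_m$, whether the simple subgroup is required to have index $4$ or any finite index.
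\end{proof}

\end{document}
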